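\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage[left=2cm,right=2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{mdframed}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\vr}{\varrho}
\newcommand{\vu}{\bm u}
\newcommand{\vv}{\bm v}
\newcommand{\vw}{\bm w}
\newcommand{\vm}{\bm m}
\newcommand{\vb}{\bm b}
\newcommand{\vz}{\bm z}
\newcommand{\vU}{\bm U}
\newcommand{\vZ}{\bm Z}
\newcommand{\vJ}{\bm J}
\newcommand{\vs}{\bm\sigma}
\newcommand{\vpsi}{\bm\psi}
\newcommand{\bvr}{\bar\varrho}
\newcommand{\bvu}{\bar{\bm u}}
\newcommand{\bvm}{\bar{\bm m}}
\newcommand{\tvr}{\tilde\varrho}
\newcommand{\tvu}{\tilde{\bm u}}
\newcommand{\Div}{\operatorname{div}}
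\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\Td}{\mathbb T^d}
\newcommand{\prst}{\mathbb P}
\newcommand{\D}{\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\MM}{\mathsf M}
\newcommand{\DD}{\mathsf D}
\newcommand{\ts}{\mathfrak t}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Generic well-posedness and unconditional convergence of stochastic collocation for the compressible Navier--Stokes system with transport noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the barotropic Navier--Stokes system on the two- or three-dimensional torus, driven by a solenoidal transport noise. We show that the problem is globally well posed for a residual set of noise spectra, in particular for some spectra of arbitrarily small intensity. For such a noise, every smooth initial state with positive density, however large, gives rise to exactly one finite energy weak solution, almost surely and for all times. Every consistent approximation converges to it strongly, and stochastic collocation converges without any boundedness hypothesis. In three dimensions we assume $1<\gamma<2$ and a moderate bulk viscosity; in two dimensions there is no restriction. The proof combines a multiscale regularity argument with the relative energy method and Baire's theorem.
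\end{abstract}

\section{Introduction}

Methods of uncertainty quantification presuppose that the random input of a model determines its output. For viscous compressible fluids this is known only as long as the flow is smooth. Global weak solutions exist for adiabatic exponents $\gamma>d/2$, see Lions \cite{Li2} and Feireisl et al.~\cite{FNP}, and a recent preprint of Hong et al.~\cite{HPZ} reaches $\gamma>4/3$ in three dimensions. Their uniqueness is open even for smooth data. Accordingly, convergence theorems for numerical schemes either concern subsequences, as in Karper \cite{Ka}, or are conditional.

Feireisl and Luk\'a\v cov\'a-Medvi\v dov\'a \cite{FL} proved that a stochastic collocation finite volume method converges provided the numerical solutions are bounded in probability. Their hypothesis expresses that blow-up is statistically negligible. It cannot be expected to hold for all data, since smooth flows may implode, see Merle et al.~\cite{MRRS}, Buckmaster et al.~\cite{BCG}, Cao-Labora et al.~\cite{CGSS}, Shao et al.~\cite{SWWZ}.

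We show that the difficulty disappears if the randomness includes a generic, arbitrarily weak stirring of the fluid. We study the \emph{Navier--Stokes system with transport noise}:
\begin{mdframed}
\begin{align}
\D\vr+\Div(\vr\vu)\,\D t+\sum_k\Div(\vr\vs_k)\circ\D W_k&=0,\label{i1}\\
\D(\vr\vu)+\big[\Div(\vr\vu\otimes\vu)+\nabla p\big]\D t+\sum_k\Div(\vr\vu\otimes\vs_k)\circ\D W_k&=\Div\mathbb S(\nabla\vu)\,\D t,\label{i2}
\end{align}
\[
\mathbb S(\nabla\vu)=\mu\Big(\nabla\vu+\nabla^t\vu-\frac2d\Div\vu\,\mathbb I\Big)+\eta\Div\vu\,\mathbb I,\qquad p=a\vr^\gamma,\quad a>0,
\]
\end{mdframed}
on $\Td=\mathbb R^d/\mathbb Z^d$. Here $W_k$ are independent Brownian motions and $\vs_k$ are solenoidal Fourier modes with square summable amplitudes $\theta$. The noise leaves the balances of total mass, momentum and energy unchanged. We suppose $\mu>0$, $\eta\ge0$, and
\begin{mdframed}
\begin{equation}\label{i3}
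d=2,\quad\gamma>1,\qquad\mbox{or}\qquad d=3,\quad 1<\gamma<2,\quad \eta<\tfrac{23}{3}\mu .
\end{equation}
\end{mdframed}
The range includes $\gamma=7/5$ and $\gamma=5/3$, for which the deterministic system admits implosion.

Our main result states that for all $\theta$ in a dense $G_\delta$ set the system has a \emph{unique global finite energy weak solution}. One and the same noise serves for all smooth data and all viscosities in \eqref{i3}, and the conclusion holds with probability one. As far as we know, no global uniqueness theorem was available for general large data in several dimensions and constant viscosities, with or without transport noise.

The model \eqref{i1}, \eqref{i2} was introduced by Breit et al.~\cite{BFHZ}; weak solutions for space dependent noise were constructed in \cite{BFHM}. Galeati \cite{Ga} observed that transport noise at high frequencies acts as a diffusion. Flandoli and Luo \cite{FlL} used this to control blow-up in the incompressible vorticity equation, and Agresti \cite{Ag1,Ag2} treated the hyperviscous and then the genuine incompressible Navier--Stokes equations. In these works the noise is strong, it is chosen according to the size of the data, and the conclusion holds with high probability.

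A genericity theorem requires more: the regularizing noises must be \emph{dense}, so an arbitrarily weak perturbation has to suffice. This is possible for a compressible fluid because its singularities require concentration of the density, cf.~Sun, Wang and Zhang \cite{SWZ}, and any positive mass diffusion prevents it. Related effects of mass diffusion appear in Feireisl and Vasseur \cite{FV} and Huang et al.~\cite{HGL}. The obstacle is that the noise mixes the density without smoothing it. Oscillations persist, as in Serre \cite{Se}, so the averaged pressure is not a function of the averaged density, and the momentum equation has a rough leading coefficient.

We add to a given smooth noise a weak noise of correlation length $1/N$ and argue in five steps.
\begin{itemize}
\item Below the scale $1/N$ we estimate the effective velocity of \cite{SWZ} in Lagrangian coordinates.
\item A two-point functional, in the spirit of Coghi and Maurelli \cite{CM}, shows that the density oscillates only on scales far below $1/N$.
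\item The averaged fields solve a system with mass diffusion, for which we obtain global bounds.
\item These bounds are carried down to the scale $1/N$ by an iteration of the type introduced by Avellaneda and Lin \cite{AL}. Large scale regularity was applied to transport noise in \cite{Ag2}.
\item The relative energy method of Feireisl, Jin and Novotn\'y \cite{FJN} gives stability with respect to the noise. We conclude by a category argument that goes back to Orlicz \cite{Or}, see also Lions \cite{Li1}.
\end{itemize}

Section \ref{P} contains the definitions and the main results, and Section \ref{C} the local theory. The first four steps are carried out in Sections \ref{S}--\ref{I}, and the last one in Section \ref{B}. The scope of the results is discussed in Section \ref{R}.

\section{Preliminaries, main results}\label{P}

The constants $a$ and $\gamma$ are fixed. We write $\|\cdot\|_q$ for the norm of $L^q(\Td)$, $\|\cdot\|_{L^q}$ for the space-time norm, and $\la\cdot,\cdot\ra$ for the scalar product in $L^2$. We set $\vm=\vr\vu$ and
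\[
L\vu=\Div\mathbb S(\nabla\vu)=\mu\Delta\vu+\lambda\nabla\Div\vu,\qquad\lambda=(1-\tfrac2d)\mu+\eta,\qquad\nu=\mu+\lambda .
\]
For $d=3$ the condition on $\eta$ in \eqref{i3} means $\lambda<8\mu$. The energy is $E(\vr,\vu)=\frac12\vr|\vu|^2+P(\vr)$, where $P=p/(\gamma-1)$. If $\int\vr\ge c>0$ and $\|\vr\|_\gamma\le C$, then the measure of $\{\vr\ge c/2\}$ is bounded below, whence
\begin{equation}\label{poin}
\|\vv\|_2^2\lesssim\|\nabla\vv\|_2^2+\int\min\{\vr,1\}|\vv|^2 .
\end{equation}

\subsection{Probability basis and noise}

Let $(\Omega,\mathfrak F,(\mathfrak F_t),\prst)$ be a filtered probability space satisfying the usual conditions. It carries independent Brownian motions $W_k$, indexed by $k=(\xi,i)$ with $\xi\in\mathbb Z^d\setminus\{0\}$ and $1\le i\le d-1$. The amplitudes range in the real Hilbert space
\[
\Theta=\big\{\theta\in\ell^2(\mathbb Z^d\setminus\{0\})\ \big|\ \theta_\xi=\theta_{\xi'}\mbox{ if }|\xi|=|\xi'|\big\}.
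\]
We call $\theta$ \emph{smooth} if it decays faster than any power of $|\xi|$. Let $(\bm e_{\xi,i})_i$ be an orthonormal basis of $\xi^\perp$. For one vector of each pair $\pm\xi$ we put
\[
\vs_k=\vs_k^\theta=2\sqrt{d/(d-1)}\;\theta_\xi\,\bm e_{\xi,i}\cos(2\pi\xi\cdot x),
\]
and for the other we replace the cosine by the sine. Then
\begin{equation}\label{cov}
\sum_k\vs^\theta_k(x)\otimes\vs^{\theta'}_k(x)=2(\theta,\theta')\,\mathbb I,\qquad\vs_k^\theta\cdot\nabla\vs_k^{\theta'}=0,\qquad\sum_k\la\bm F,\vs^\theta_k\ra^2\le2\|\theta\|^2\|\bm F\|_1^2 .
\end{equation}
In particular, the It\^o correction in \eqref{i1}, \eqref{i2} is $\|\theta\|^2\Delta$.

\subsection{Weak solutions and consistent approximations}

\begin{Definition}[{\bf Admissible data}]
The data $\vz=(\vr_0,\vu_0,\mu,\eta)$ are \emph{admissible} if $\vr_0,\vu_0\in C^4(\Td)$, $\vr_0>0$, and \eqref{i3} holds. We denote by $\mathcal D_n$ the set of admissible data with $\|(\vr_0,1/\vr_0,\vu_0)\|_{C^4}\le n$, $1/n\le\mu\le n$, $\eta\le n$, and, if $d=3$, $\eta\le\frac{23}3\mu-\frac1n$.
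\end{Definition}

Consider a progressively measurable triple $S=(\vr,\vu,\vv)$ such that $\vr\ge0$, the total energy is locally bounded in time, $\vu\in L^2_{\rm loc}([0,\infty);L^2)$ and $\vv\in L^2_{\rm loc}([0,\infty);W^{1,2})$. The field $\vv$ allows for a reconstruction of a discontinuous numerical velocity. For smooth $\psi(x)$, $\vpsi(x)$ we define residuals $e_1,e_2,e_3$ by
\begin{align}
\la\vr(t)-\vr_0,\psi\ra&=\int_0^t\big[\la\vm,\nabla\psi\ra+\|\theta\|^2\la\vr,\Delta\psi\ra\big]\D s+\sum_k\int_0^t\la\vr,\vs_k\cdot\nabla\psi\ra\D W_k+e_1[\psi](t),\nonumber\\
\la\vm(t)-\vm_0,\vpsi\ra&=\int_0^t\big[\la\vr\vu\otimes\vu+p\mathbb I-\mathbb S(\nabla\vv),\nabla\vpsi\ra+\|\theta\|^2\la\vm,\Delta\vpsi\ra\big]\D s\nonumber\\
&\qquad+\sum_k\int_0^t\la\vm,\vs_k\cdot\nabla\vpsi\ra\D W_k+e_2[\vpsi](t),\label{weak}\\
\int E(\vr,\vu)(t)&+\int_0^t\!\!\int\mathbb S(\nabla\vv):\nabla\vv=\int E(\vr_0,\vu_0)+e_3(t).\nonumber
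\end{align}

\begin{Definition}\label{DW}
The pair $(\vr,\vu)$ is a \emph{finite energy weak solution} if, with $\vv=\vu$, we have $e_1=e_2=0$ and $e_3\le0$ for all $t\ge0$, a.s. A sequence $S_j$ is a \emph{consistent approximation} if, for all $T$, $\psi$, $\vpsi$, its residuals satisfy
\[
\sup_{t\le T}\big(|e_{1,j}[\psi]|+|e_{2,j}[\vpsi]|+e_{3,j}^+\big)+\|\vu_j-\vv_j\|_{L^2((0,T)\times\Td)}\to0\quad\mbox{in probability}.
\]
\end{Definition}

Convergence is measured by
\[
\mathsf d_T(S,S')=\|\vr-\vr'\|_{L^\infty(0,T;L^\gamma)}+\|\sqrt\vr\vu-\sqrt{\vr'}\vu'\|_{L^\infty(0,T;L^2)}+\|\vv-\vv'\|_{L^2(0,T;W^{1,2})}.
\]

\subsection{Main results}

\begin{mdframed}
\begin{Theorem}[{\bf Generic well-posedness}]\label{T1}
There is a dense $G_\delta$ set $\Theta_{\rm reg}\subset\Theta$ such that the following holds for every $\theta\in\Theta_{\rm reg}$, all admissible data, and every probability basis.
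\begin{enumerate}
\item There is a finite energy weak solution $S$ on $[0,\infty)$. It is adapted to the filtration generated by $(W_k)$, and it satisfies the energy equality $e_3(t)=0$ for a.a.\ $t$.
\item Any finite energy weak solution with the same data coincides with $S$ a.s.
\item Any consistent approximation satisfies $\mathsf d_T(S_j,S)\to0$ in probability for every $T$.
\end{enumerate}
\end{Theorem}
\end{mdframed}

Next we let the data be random and independent of the noise. As in \cite{FL}, they are defined on a compact metric space $\Omega'$ with a complete Borel probability measure $\prst'$. We write $\vz_j\to\vz$ if the viscosities and the total energies converge and $(\vr_{0,j},\vm_{0,j})$ converge in distributions. Riemann integrability of the data, which is assumed in \cite{FL}, implies continuity in this sense at $\prst'$-a.a.\ points. A method $\vz\mapsto S_h(\vz)$ is called \emph{consistent} if $S_{h_j}(\vz_j)$ is a consistent approximation for $\vz$ whenever $\vz_j\to\vz$ and $h_j\to0$. By the energy inequality, the exact solution map is an example.

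\begin{mdframed}
\begin{Corollary}[{\bf Unconditional convergence of collocation}]\label{C1}
Let $\theta\in\Theta_{\rm reg}$, let $\vz(\omega')$ be admissible data that are continuous at $\prst'$-a.a.\ $\omega'$, and let $S_h$ be a consistent method. Let $(\Omega^M_m)_m$ be finite Borel partitions of $\Omega'$ whose diameters tend to zero, let $\omega^M_m\in\Omega^M_m$, and let $h(M)\to0$. Then, for every $T$,
\[
\mathsf d_T\Big(\sum_m1_{\Omega^M_m}S_{h(M)}(\vz(\omega^M_m)),\ S(\vz)\Big)\to0\quad\mbox{in }\prst'\otimes\prst\mbox{-probability}.
\]
\end{Corollary}
\end{mdframed}

Both statements rest on a result for classical solutions. Fix a nonzero radial function $\chi\in C_c^\infty(B_{1/4})$ and set $\mathbb Q=c\,(\nabla^2-\mathbb I\Delta)(\chi*\chi)$, with $c>0$ such that $\mathbb Q(0)=\mathbb I$. The Fourier transform of $\mathbb Q$ is a nonnegative radial multiple of the projection onto $\xi^\perp$. Hence, for $\kappa>0$ and $N\in\mathbb N$, the periodization of $2\kappa\mathbb Q(N(x-y))$ is the covariance $\sum_k\vs_k(x)\otimes\vs_k(y)$ associated with a smooth $\hat\theta^N\in\Theta$, and $\|\hat\theta^N\|^2=\kappa$. Given $\theta^0\in\Theta$, we put
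\begin{equation}\label{thN}
\theta^N_\xi=\pm\big((\theta^0_\xi)^2+(\hat\theta^N_\xi)^2\big)^{1/2}\ \mbox{ with the sign of }\theta^0_\xi,\qquad\mbox{so that}\quad\|\theta^N-\theta^0\|^2\le\kappa .
\end{equation}
For smooth $\theta$ there is a maximal classical solution, see Section \ref{C}. Let $\tau_K$ be the first time at which $\|(\vr,1/\vr,\vu)\|_{C^2}\ge K$.

\begin{mdframed}
\begin{Theorem}[{\bf Density of regularizing noises}]\label{T2}
Let $\theta^0\in\Theta$ have finite support, and let $\kappa>0$, $T>0$, $n\in\mathbb N$ be arbitrary. Then the classical solutions driven by $\theta^N$ satisfy
\[
\lim_{N\to\infty}\ \lim_{K\to\infty}\ \sup_{\vz\in\mathcal D_n}\prst[\tau_K\le T]=0 .
\]
\end{Theorem}
\end{mdframed}

We prove Theorem \ref{T2} first and deduce the other two statements in Section \ref{B}.

\section{Properties of classical solutions}\label{C}

Let $\theta$ be smooth. The equation $\D\Phi=\sum_k\vs_k(\Phi)\D W_k$ generates a flow $\Phi_t$ of volume preserving diffeomorphisms. It is H\"older continuous in time, with any exponent below $1/2$, with values in every $C^m$, see Kunita \cite[Chapter 4]{Ku}. Put $\DD^\Phi f=(\partial_t(f\circ\Phi_t))\circ\Phi_t^{-1}$. As in \cite{BFHM}, the system can be read pathwise:
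\begin{equation}\label{path}
\DD^\Phi\vr+\Div\vm=0,\qquad\DD^\Phi\vm+\Div(\vm\otimes\vu)+\nabla p=L\vu .
\end{equation}
A \emph{classical solution} is a solution of \eqref{path} with $\vr>0$ such that, locally in time,
\[
\vr\circ\Phi\in C_tW^{3,6}\cap C^1_tW^{2,6},\qquad\vu\circ\Phi\in L^6_tW^{4,6}\cap W^{1,6}_tW^{2,6}\subset C_tW^{11/3,6}.
\]
Since $\frac{\D}{\D t}\int f=\int\DD^\Phi f$, it satisfies the energy equality. It\^o's formula for $\psi(\Phi_t)$ shows that it satisfies \eqref{weak} with zero residuals.

\begin{Lemma}\label{Lloc}
For admissible data there is a unique maximal classical solution on $[0,T_{\max})$, $T_{\max}>0$. It is an adapted functional of $\Phi$.
\end{Lemma}

\begin{proof}
We use the usual Lagrangian argument; see \cite{DHZ} for a related stochastic setting. The particle paths are $X_t=\Phi_t(Y_t)$, where $\partial_tY=(\nabla\Phi_t(Y))^{-1}\vU$ and $\vU=\vu\circ X$. Then $\vr\circ X=\vr_0/\det\nabla X$, and \eqref{path} is equivalent to
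\begin{equation}\label{lag}
\vr_0\,\partial_t\vU=\Div\Big[\Big(\mathbb S\big(\nabla\vU(\nabla X)^{-1}\big)-p(\vr_0/\det\nabla X)\,\mathbb I\Big)\cof\nabla X\Big].
\end{equation}
Let $\vU$ range in a ball of $L^6(0,t;W^{4,6})\cap W^{1,6}(0,t;W^{2,6})$. As $t\to0$, the map $\vU\mapsto\nabla X-\mathbb I\in C([0,t];W^{3,6})$ tends to zero together with its Lipschitz constant. As $W^{3,6}$ is an algebra, the right-hand side of \eqref{lag} equals $L\vU-\nabla p(\vr_0)$ plus a term that is small, with a small Lipschitz constant, in $L^6(0,t;W^{2,6})$. Maximal regularity for $\vr_0\partial_t-L$, see \cite{DHP}, and the contraction principle give a unique local solution. Its life span is bounded below in terms of $\|(\vr_0,1/\vr_0)\|_{W^{3,6}}$, $\|\vu_0\|_{W^{11/3,6}}$ and $\|\Phi\|_{C^{1/4}_tC^7}$. The iteration is causal and measurable in $\Phi$.
\end{proof}

We shall use the effective velocity and the effective viscous flux,
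\[
\vw=\vu-\nu^{-1}\nabla\Delta^{-1}p,\qquad G=\nu\Div\vu-p=\nu\Div\vw-\int p .
\]
Thus $L\vw=L\vu-\nabla p$, and along particle paths
\begin{equation}\label{ode}
\nu\,\frac{\D}{\D t}\log\vr=-p-G .
\end{equation}

\begin{Lemma}[{\bf Continuation}]\label{Lcont}
Let $\vz\in\mathcal D_n$, $T'\le\min\{T,T_{\max}\}$, and $\|p\|_\infty+\|\vw\|_{C^{1,1/64}}\le A$ on $[0,T')$. Then $T'<T_{\max}$, and $\|(\vr,1/\vr,\vu)\|_{C^2}$ is bounded on $[0,T']$ in terms of $A$, $n$, $T$ and $\|\Phi\|_{C^{1/4}([0,T];C^7)}$.
\end{Lemma}

\begin{proof}
By \eqref{ode}, $1/\vr$ is bounded. The velocity is log-Lipschitz, so $X_t$ and $X_t^{-1}$ are uniformly H\"older continuous. Since $G$ is H\"older continuous in $x$, so is $\vr$, by \eqref{ode} and Gronwall's lemma. Schauder estimates for $\nabla\Delta^{-1}p$ now bound $\nabla\vu$.

Consequently $\vu\circ\Phi$ solves a linear parabolic system with H\"older continuous leading coefficients. Maximal regularity and the transport estimate for the density give
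\[
\int_0^t\|\vu\|^6_{W^{m+2,6}}\lesssim1+\int_0^t\|\vr\|^6_{W^{m+1,6}},\qquad\|\vr(t)\|_{W^{m+1,6}}\lesssim1+\int_0^t\|\vu\|_{W^{m+2,6}}
\]
for $m=0$, and Gronwall's lemma bounds both sides. Differentiating the equations, we obtain the same for $m=1$ and then $m=2$. The only new terms of top order are $\nabla^m\vr\,\nabla^2\vu$. They are absorbed by means of the previous bound on $\|\vr\|_{W^{m,6}}$ and the compact embedding $W^{3,6}\subset C^2$. Hence the norms that determine the life span in Lemma \ref{Lloc} stay bounded.
\end{proof}

In particular, $\tau_K<T_{\max}$ whenever $T_{\max}<\infty$.

\section{Regularity at small scales}\label{S}

\subsection{Setting for the proof of Theorem \ref{T2}}

The law of the solution depends only on the covariance of the noise. We may therefore replace the noise $\theta^N$ by the sum of two independent noises with amplitudes $\theta^0$ and $\hat\theta^N$. In Sections \ref{S}--\ref{I}, $\Phi$ is the flow of the sum, $\Psi$ is the flow of the first summand, and $\vs_k$, $W_k$ refer to the second one. Thus
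\begin{equation}\label{qv}
\sum_k\la\bm F,\vs_k\ra^2\lesssim\min\big\{\|\bm F\|_1^2,\ N^{-d}\|\bm F\|_2^2\big\}.
\end{equation}
We write $\DD=\DD^\Psi$. The flow $\Psi_t^{-1}\circ\Phi_t$ is generated by the pull-backs of the fields $\vs_k$ under $\Psi_t$. Hence It\^o's formula gives
\begin{equation}\label{ito}
\D\la f,\psi\ra=\big[\la\DD^\Phi f,\psi\ra+\la f,\DD\psi+\kappa\Delta\psi\ra\big]\D t+\sum_k\la f,\vs_k\cdot\nabla\psi\ra\,\D W_k .
\end{equation}
By independence, $\psi$ may depend on the whole path of $\Psi$. We use two mollifiers,
\[
f_r=e^{r^2\Delta}f,\qquad\MM_rf=(f\circ\Psi_t)_r\circ\Psi_t^{-1}.
\]
Both are symmetric Markov operators, and $\MM_r$ commutes with $\DD$.

Let $\ep>0$ be a sufficiently small number depending only on $\gamma$, and set
\[
\Gamma=N^{1/1000},\qquad\ell=\Gamma^{-25},\qquad Q=10\gamma/\ep,\qquad\MM=\MM_{\ell^2}.
\]
Fix a large number $\mathfrak K$. Let $\ts$ be the minimum of $T$, $T_{\max}$, and the first time at which one of the following inequalities fails:
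\begin{mdframed}
\begin{equation}\label{boot}
\|\vr\|_Q+\|1/\vr\|_Q<N^\ep,\qquad\|p\|_\infty+\|\vw\|_{C^1}<\Gamma,\qquad\|\Psi\|_{C^{1/3}([0,t];C^5)}<\mathfrak K .
\end{equation}
\end{mdframed}
We shall improve the first two inequalities with probability tending to one. The following conventions apply until the end of Section \ref{I}.
\begin{itemize}
\item All estimates refer to times $t<\ts$, all stochastic integrals are stopped at $\ts$, and $N$ is large. The letter $M$ denotes a continuous local martingale.
\item Constants in $\lesssim$ may depend on $n,T,\kappa,\theta^0,\mathfrak K,\ep$, but not on $N$ or on $\vz\in\mathcal D_n$. We write $A\prec B$ if $A\lesssim N^{C\ep}B$, where $C$ depends only on $\gamma$.
\item A statement holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-m})$ for every $m$.
\end{itemize}

The energy equality and \eqref{poin} give
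\begin{equation}\label{en}
\sup_t\big(\|\vr\|_\gamma+\|\sqrt\vr\vu\|_2\big)+\|\vu\|_{L^2_tW^{1,2}}\lesssim1 .
\end{equation}
From \eqref{boot}, \eqref{ode} and the John--Nirenberg inequality we get
\begin{equation}\label{crude}
\begin{gathered}
\|(\vr,\log\vr,\vu,\Div\vu,G)\|_\infty\lesssim\Gamma,\qquad\int e^{c|\nabla\vu|/\Gamma}\lesssim1,\\
|\vu(x+z)-\vu(x)|\lesssim\Gamma|z|\log(2+1/|z|).
\end{gathered}
\end{equation}
Chebyshev's inequality yields
\begin{equation}\label{bad}
N^{-2\ep}\le\vr(t)\le N^{2\ep}\quad\mbox{outside a set of measure at most }2N^{-10}.
\end{equation}

\subsection{High frequencies of the effective velocity}

Let $\Delta_j$, $j=1,2,4,\dots$, be the Littlewood--Paley blocks at frequency $j$. Their kernels decay rapidly, so that for $jh\ge1$
\begin{equation}\label{bern}
\|\Delta_jf\|_\infty\lesssim(jh)^{3/q}\,[f]_{q,h},\qquad[f]_{q,h}=\sup_x\Big(h^{-d}\int_{B_h(x)}|f|^q\Big)^{1/q}.
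\end{equation}

\begin{Proposition}\label{PS}
There is an absolute constant $C_0$ such that w.o.p.
\[
j\|\Delta_j\vw(t)\|_\infty\lesssim\Gamma N^{-\ep}(N/j)^{1/64}\qquad\mbox{for all }t<\ts,\ j\ge N^{1+C_0\ep}.
\]
In particular, $\|\vw\|_{C^{1,1/64}}+\|G\|_{C^{1/64}}\lesssim N$.
\end{Proposition}

\begin{proof}
\emph{Step 1: the flow.} After the rescaling $(t,x)\mapsto(N^2t,Nx)$, all derivatives of the covariance are bounded uniformly in $N$. Restart the rescaled flow at an integer time. By \cite[Section 4.6]{Ku} and Kolmogorov's criterion, the norm of its gradient in $C^{1/4}([0,2];C^2)$ on a unit cube has moments of all orders, uniformly in $N$. There are $O(N^5)$ such boxes, and the Jacobian determinant is one. Hence w.o.p.\ the maps $\Phi_{t,s}=\Phi_s\circ\Phi_t^{-1}$ satisfy
\begin{equation}\label{flow}
\|\nabla\Phi_{t,s}-\mathbb I\|_\infty+N^{-1}\|\nabla^2\Phi_{t,s}\|_\infty\le N^\ep(N^2|t-s|)^{1/4}\quad\mbox{for }|t-s|\le N^{-2}.
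\end{equation}
The rest of the proof is pathwise.

\emph{Step 2: Lagrangian coordinates.} Fix $t<\ts$ and $0<\tau\le N^{-2-8\ep}$. Let $X_s$, $t-\tau\le s\le t$, be the particle paths labelled so that $X_t={\rm id}$. If $s<0$, all quantities are given their values at $s=0$. By \eqref{crude}, $\det\nabla X=1+O(\tau\Gamma)$.

Write $X_s=\Phi_{t,s}(Y_s)$. Then $\partial_s\nabla Y=\mathbb B\nabla Y$ with $|\mathbb B|\lesssim|\nabla\vu|\circ X+N\Gamma$. The bound $|\nabla Y-\mathbb I|\le\exp(\int|\mathbb B|\D s)-1$, Jensen's inequality in $s$, and \eqref{crude} give $\|\nabla Y-\mathbb I\|_{4Q}\lesssim\tau N\Gamma$. Therefore
\[
\|\nabla X-\mathbb I\|_{4Q}\lesssim N^\ep(N^2\tau)^{1/4}.
\]
Put $\rho=\vr(t)$ and $\vZ(s)=\vu(s,X_s)-\nu^{-1}\nabla\Delta^{-1}p(t)$. Then $\vZ(t)=\vw(t)$, and \eqref{lag} reads
\begin{equation}\label{Z}
\begin{gathered}
\rho\,\partial_s\vZ-L\vZ=\Div\mathbb F+\bm f,\\
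\|\mathbb F\|_Q\lesssim\Gamma N^\ep(N^2\tau)^{1/4},\qquad\|\bm f\|_\infty\lesssim1,\qquad\|\nabla\vZ\|_Q\lesssim\Gamma .
\end{gathered}
\end{equation}
Here $\bm f=-1_{\{s<0\}}\det\nabla X\,(L\vu_0-\nabla p(\vr_0))\circ X$. Note that $\rho$ does not depend on $s$.

\emph{Step 3: weighted estimates.} We use exponential weights as in Davies \cite{Da}. Let $\Lambda=\tau^{-\ep}$, $h^2=\Lambda\tau$, and $\phi=h^{-d}\exp(-{\rm dist}(\cdot,x)/h)$ for an arbitrary point $x$. By \eqref{boot}, $[\rho^{\pm1}]_{Q,h}\lesssim\Lambda$ and $|\{\rho<1/\Lambda\}|\le\tau^3$. Let $\|\cdot\|_*$ be the norm of $L^2(\rho\phi)$. H\"older's inequality on $\{\rho<1/\Lambda\}$ and the embedding $W^{1,2}\subset L^6$, applied to $\sqrt\phi\,\bm y$, give
\begin{equation}\label{coer}
h^{-2}\int\phi|\bm y|^2\le2\tau^{-1}\|\bm y\|_*^2+C\tau\int\phi|\nabla\bm y|^2 .
\end{equation}
In $L^2(\rho\phi)$, the quadratic form of $\mathcal A=-\rho^{-1}L$ is
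\[
\int\phi\big(\mu|\nabla\bm y|^2+\lambda|\Div\bm y|^2\big)+O\Big(h^{-1}\int\phi|\bm y||\nabla\bm y|\Big).
\]
By \eqref{coer}, the form of $\mathcal A+C/\tau$ is sectorial with a uniform angle, and its real part dominates $\frac\mu2\int\phi|\nabla\bm y|^2$. Hence $\|\mathcal A^me^{-\tau\mathcal A}\|\lesssim\tau^{-m}$ in this space for $m=1,2$.

Split $\vw(t)=\vZ_1+\vZ_2$ with $\vZ_1=e^{-\tau\mathcal A}\vZ(t-\tau)$. By Morrey's inequality, $\vZ(t-\tau)$ differs from a constant by $O(\Lambda^C\Gamma\sqrt\tau)$ in $\|\cdot\|_*$, and $\mathcal A$ annihilates constants. Thus $\bm y=\mathcal A\vZ_1$ satisfies
\[
\tau^{-1}\|\bm y\|_*^2+\int\phi|\nabla\bm y|^2\lesssim\tau^{-1}\|\bm y\|_*^2+\|\mathcal A\bm y\|_*\|\bm y\|_*\lesssim\Lambda^C\Gamma^2\tau^{-2}.
\]
With \eqref{coer} and Sobolev's inequality on $B_h(x)$ we obtain $[\bm y]_{6,h}\lesssim\Lambda^C\Gamma\tau^{-1/2}$. The energy estimate for \eqref{Z} with zero initial value gives $\|\vZ_2\|_*^2\lesssim\iint\phi(|\mathbb F|^2+h^2|\bm f|^2)$. Since $x$ is arbitrary and $L\vZ_1=-\rho\bm y$, H\"older's inequality yields
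\[
[L\vZ_1]_{4,h}\lesssim\Lambda^C\Gamma\tau^{-1/2},\qquad[\vZ_2]_{3/2,h}\lesssim\Lambda^C\Gamma\sqrt\tau\,(N^2\tau)^{1/4}.
\]

\emph{Step 4: choice of $\tau$.} For $\omega=j\sqrt\tau\ge1$, \eqref{bern} gives
\[
j\|\Delta_j\vw(t)\|_\infty\lesssim\Lambda^C\Gamma\big(\omega^{-1/4}+\omega^{7/2}(N/j)^{1/2}\big).
\]
We take $\omega=(j/N)^{1/8}$. Then $N^2\tau=(N/j)^{7/4}$ and $\Lambda\le j^{2\ep}$, and the right-hand side is $\lesssim\Gamma j^{C\ep}(N/j)^{1/32}$. The claim follows for $C_0$ large and $\ep$ small.
\end{proof}

\section{Mixing of the density}\label{M}

Fix $\alpha\in\mathbb R\setminus[0,1]$ and let $f=\vr^\alpha$. Then
\[
\DD^\Phi f=-\Div(f\vu)+(1-\alpha)f\Div\vu,\qquad\|f\|_\infty\le e^{C\Gamma},\qquad\|f_\ell\|_2\ge\|f\|_1\gtrsim1,
\]
the last bound by Jensen's inequality. We regard $f$ as a periodic function on $\mathbb R^d$. For an even kernel $V$, It\^o's formula for $V(\Phi_t(y)-\Phi_t(y'))$ gives
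\begin{equation}\label{two}
\begin{gathered}
\D\la f,V*f\ra=\big[\la f,\mathcal LV*f\ra+2\la\DD^\Phi f,V*f\ra\big]\D t+\D M,\\
\mathcal L=\mathcal L_N+\mathbb A(z):\nabla^2,\qquad\mathcal L_N=2\kappa(\mathbb I-\mathbb Q(Nz)):\nabla^2 .
\end{gathered}
\end{equation}
The matrix $\mathbb A$ accounts for the noise $\theta^0$ and the periodic translates of $\mathbb Q$, and $|\mathbb A(z)|\lesssim|z|^2$. We set
\[
r_0=N^{-200},\qquad D=\|f_{r_0}\|_2^2-\|f_\ell\|_2^2\ \ge\ \|f_{r_0}-f_\ell\|_2^2,
\]
where the inequality follows from Plancherel's theorem. Since $f\ge0$, and the indicator of a ball of radius $r\ge r_0$ is bounded by a multiple of its mollification at scale $r_0$, we have
\begin{equation}\label{ball}
\la f,1_{B_r}*f\ra\lesssim r^d\|f_{r_0}\|_2^2\qquad\mbox{for }r\ge r_0 .
\end{equation}

\begin{Lemma}\label{Lmix}
There is a process $Y\ge0$ with $Y(0)\lesssim\ell^{3/2}$ and
\[
\D Y+\tfrac12D\,\D t\le\ell^{3/2}\|f_\ell\|_2^2\,\D t+\D M .
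\]
\end{Lemma}

\begin{proof}
As $\mathbb Q$ is isotropic and solenoidal, $\mathcal L_NV=r^{1-d}(r^{d-1}b(r)V')'$ for radial $V$, where
\[
b(r)=2\kappa\big(1-\mathbb Q_{11}(Nr,0,\dots,0)\big)\asymp\min\{1,N^2r^2\},\qquad r|b'|\lesssim b .
\]
The lower bound on $b$ follows from the positivity of the Fourier transform of $\mathbb Q$.

Let $g^r$ be the kernel of $e^{2r^2\Delta}$ on $\mathbb R^d$ and let $\mathfrak m(r)=\int_{B_r}(g^{r_0}-g^\ell)$. Then $\mathfrak m\ge0$ and $\mathfrak m+r|\mathfrak m'|\lesssim\min\{(r/r_0)^d,e^{-r/\ell}\}$. Define
\[
V(z)=\int_{|z|}^\infty\frac{\mathfrak m(r)}{|\partial B_1|\,r^{d-1}b(r)}\,\D r\ge0,\qquad Y=\la f,V*f\ra .
\]
Then $\mathcal L_NV=g^\ell-g^{r_0}$, so that $\la f,\mathcal L_NV*f\ra=-D$. The singularity of $V$ is logarithmic, $|z||\nabla V|+|z|^2|\nabla^2V|$ is bounded, and distinct trajectories of $\Phi$ never meet. Hence \eqref{two} applies.

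The transport term in \eqref{two} equals $\iint f(x)f(y)\nabla V(x-y)\cdot(\vu(x)-\vu(y))$. By \eqref{crude}, all drift terms other than $-D$ are therefore bounded by $C\Gamma\la f,\mathcal K*f\ra$, where
\[
\mathcal K=V+|z|\log\Big(2+\frac1{|z|}\Big)|\nabla V|+|z|^2|\nabla^2V|\lesssim\log\Big(2+\frac1{|z|}\Big)\frac{|z|^2+N^{-2}}{(|z|+r_0)^d}\,e^{-|z|/\ell}.
\]
The region $|z|\le e^{-\Gamma^2}$ contributes at most $N^Ce^{C\Gamma-\Gamma^2}$. Elsewhere the logarithm is $O(\Gamma^2)$, and we sum \eqref{ball} over dyadic $r\ge r_0$. This gives
\[
\la f,\mathcal K*f\ra\lesssim\Gamma^2(\ell^2+N^{-2}\log N)\|f_{r_0}\|_2^2\lesssim\Gamma^2\ell^2\big(D+\|f_\ell\|_2^2\big).
\]
Since $\Gamma^3\ell^2=o(\ell^{3/2})$, both assertions follow.
\end{proof}

By Lemma \ref{Lmix}, $f$ has almost no content at scales between $r_0$ and $\ell$. By Proposition \ref{PS}, $G$ has almost none below $r_0$. Thus only the average $\MM G$ acts on the moments of the density. We use this twice.

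\begin{Lemma}\label{Lp}
Fix $\beta\in[2,6]$. With probability tending to one,
\[
\|p\|_{L^\beta}\lesssim1+\|\MM\Div\vu\|_{L^\beta}+\|\MM\vr\|^\gamma_{L^{\gamma\beta}} .
\]
\end{Lemma}

\begin{proof}
Take $\alpha=\gamma(\beta-1)>1$, so that $f$ is a multiple of $p^{\beta-1}$ and $f\lesssim\Gamma^5$. From $\nu\frac{\D}{\D t}\int f=(1-\alpha)\int(p+G)f$ we get $\iint pf\le C+|\iint Gf|$. Writing $f=(f-f_{r_0})+(f_{r_0}-f_\ell)+f_\ell$, we find
\[
|\la G-\MM G,f\ra|\lesssim r_0^{1/64}\Gamma^5\|G\|_{C^{1/64}}+\Gamma\sqrt D+\Gamma\ell^2\|\nabla f_\ell\|_1 .
\]
Lemma \ref{Lmix} gives $\mathbb E\int\Gamma^2D\,\D t\lesssim\Gamma^{12}\ell^{3/2}\to0$. The first term tends to zero by Proposition \ref{PS}, and the last one is $O(\Gamma^6\ell)$. Hence $\|p\|_{L^\beta}\lesssim1+\|\MM G\|_{L^\beta}$ with probability tending to one.

By H\"older's inequality,
\begin{equation}\label{hold}
\MM p\lesssim(\MM\vr)^{1-\iota}\big(\MM(p^\beta)\big)^\iota,\qquad\iota=\frac{\gamma-1}{\gamma\beta-1}<\frac1\beta .
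\end{equation}
Young's inequality then gives, for every $\delta>0$,
\begin{equation}\label{abs}
\|\MM p\|_{L^\beta}\le\delta\|p\|_{L^\beta}+C_\delta\|\MM\vr\|^\gamma_{L^{\gamma\beta}} .
\end{equation}
As $\MM G=\nu\MM\Div\vu-\MM p$, the lemma follows.
\end{proof}

\begin{Lemma}\label{Lmom}
With probability tending to one,
\[
\sup_t\int(\vr^Q+\vr^{-Q})\le N^\ep\exp\Big(C\int_0^{\ts}\big(\|\vu\|_\infty^2+\|\MM G\|_6^2\big)\D t\Big).
\]
\end{Lemma}

\begin{proof}
Let $\alpha=\pm Q$. In both cases $(1-\alpha)f\Div\vu\le\frac{1-\alpha}\nu Gf+C(f+1)$. We apply \eqref{two} to $V=g^\ell$, for which $\la f,V*f\ra=\|f_\ell\|_2^2$. By \eqref{ball} and $|z|^2|\nabla^2g^\ell|\lesssim g^{2\ell}$,
\[
\la f,\mathcal Lg^\ell*f\ra\le-2\kappa\|\nabla f_\ell\|_2^2+C\ell^{-5}N^{-2}\|f_{r_0}\|_2^2+C\|f_\ell\|_2^2 .
\]
The transport term is $2\la(f\vu)_\ell,\nabla f_\ell\ra\le2\|\vu\|_\infty\|f_\ell\|_2\|\nabla f_\ell\|_2$. With $F=g^\ell*f=(f_\ell)_\ell$, we write
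\[
\la Gf,F\ra=\la f-f_{r_0},GF\ra+\la f_{r_0}-f_\ell,GF\ra+\la G-\MM G,f_\ell F\ra+\la\MM G,f_\ell F\ra .
\]
Up to a constant, these four terms are bounded by
\[
r_0^{1/64}\ell^{-4}\|G\|_{C^{1/64}}\|f\|_1^2,\quad\Gamma\sqrt D\,\|f_\ell\|_2,\quad\Gamma\ell^2\|f_\ell\|_2\|\nabla f_\ell\|_2,\quad\|\MM G\|_6\|f_\ell\|_2\|f_\ell\|_{W^{1,2}} .
\]
We absorb the gradients and add $\ell^{-1}$ times the inequality of Lemma \ref{Lmix}, which absorbs $C\Gamma^2D$. For $Z=\|f_\ell\|_2^2+\ell^{-1}Y$ we obtain $Z(0)\lesssim1$ and
\[
\D Z\le C\mathfrak aZ\,\D t+\D M,\qquad\mathfrak a=1+\|\vu\|_\infty^2+\|\MM G\|_6^2+N^{-1}\|G\|_{C^{1/64}} .
\]
The nonnegative supermartingale $Z\exp(-C\int_0^t\mathfrak a)$ exceeds $N^\ep$ with probability $O(N^{-\ep})$. We conclude by Proposition \ref{PS} and $\int f\le\sqrt Z$.
\end{proof}

\section{The averaged system}\label{A}

In the variables $y=\Psi_t^{-1}(x)$ we have $\DD=\partial_t$ and $\partial_{x_i}=B_{ji}\partial_{y_j}=\partial_{y_j}(B_{ji}\,\cdot)$, where $B=(\nabla\Psi_t)^{-1}$. H\"older continuity in time always refers to these variables. We use two standard facts.
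\begin{enumerate}
\item[(P1)] The fundamental solution of $\DD-\kappa\Delta$ and its first derivatives obey the same Gaussian bounds as the heat kernel, see Friedman \cite{Fr}.
\item[(P2)] Let $\DD\bm y-\Div(\mathbb C\nabla\bm y)=\Div\mathbb F$, where the tensor $\mathbb C$ is H\"older continuous and uniformly positive definite, and let $2\le\beta<\infty$. Then $\|\bm y(0)\|_{C^1}+\|\mathbb F\|_{L^\beta}$ controls $\nabla\bm y$ in $L^\beta$, see Dong and Kim \cite{DK}. By the parabolic embeddings it also controls $\bm y$ in $L^{\beta'}$ if $\beta'<\infty$ and $\frac1{\beta'}\ge\frac1\beta-\frac1{d+2}$, and in $C^{\alpha/2,\alpha}$ if $0<\alpha\le1-\frac{d+2}\beta$.
\end{enumerate}

\subsection{Derivation}

Define $R$ and $\vJ$ by
\begin{equation}\label{RJ}
\DD R-\kappa\Delta R=-\Div\vm,\qquad\DD\vJ-\kappa\Delta\vJ=\Div\big(\mathbb S(\nabla\vu)-p\mathbb I-\vm\otimes\vu\big),
\end{equation}
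with initial values $\vr_0$, $\vm_0$. By (P2) and \eqref{crude},
\begin{equation}\label{RH}
\|(R,\vJ)\|_{C^{3/8,3/4}}\lesssim\Gamma^3 .
\end{equation}

\begin{Lemma}\label{Lav}
For each $r\in[1/N,1]$ we have w.o.p.
\[
\|\MM_r(\vr-R)\|_{L^\infty}+\Gamma^{-1}\|\MM_r(\vm-\vJ)\|_{L^\infty}\prec(Nr)^{-1}.
\]
\end{Lemma}

\begin{proof}
Let $\psi$ solve $\DD\psi+\kappa\Delta\psi=0$, where $\psi(t)$ is the kernel of $\MM_r$ at the point $x$. By \eqref{ito},
\[
\MM_r(\vr-R)(t,x)=\sum_k\int_0^t\la\vr,\vs_k\cdot\nabla\psi\ra\D W_k .
\]
The energy identity gives $\iint|\nabla\psi|^2\lesssim r^{-d}$, and $|\nabla\psi|\lesssim r^{-4}$. By \eqref{qv} and \eqref{bad}, the quadratic variation is $\prec(Nr)^{-d}$. The exponential martingale inequality proves the bound at fixed $(t,x)$. The increments of the stopped integral in $(t,x)$ satisfy Kolmogorov's moment condition with constants polynomial in $N$. It therefore suffices to take a union bound over a grid of polynomial cardinality. The proof for $\vm$ is the same, since $|\vm|\lesssim\Gamma\vr$.
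\end{proof}

We introduce the averaged fields
\[
\bvr=\MM R,\qquad\bvm=\MM\vJ,\qquad\bvu=\bvm/\bvr,\qquad\bar p=\MM p .
\]

\begin{Lemma}\label{Lsys}
W.o.p.\ we have $\frac12\MM\vr\le\bvr\le2\MM\vr$ and
\begin{equation}\label{sys}
\begin{aligned}
\DD\bvr+\Div(\bvr\vb)&=\kappa\Delta\bvr,\\
\DD(\bvr\bvu)+\Div(\bvr\bvu\otimes\vb)+\nabla\bar p&=\kappa\Delta(\bvr\bvu)+L\bvu+\Div\mathbb F,
\end{aligned}
\end{equation}
where
\begin{equation}\label{err}
|\bvu-\vu|+|\vb-\vu|+|\bvr\vb-\MM\vm|+|\mathbb F|\le\ell,\qquad|\nabla\bvu-\MM\nabla\vu|\le1 .
\end{equation}
\end{Lemma}

\begin{proof}
Lemma \ref{Lav} with $r=N^{-1/2}=\ell^{20}$, together with \eqref{RH}, gives
\begin{equation}\label{dual}
|\la\vr-R,\psi\ra|+|\la\vm-\vJ,\psi\ra|\lesssim\Gamma^3\ell^{20}\|\psi\|_{W^{1,1}} .
\end{equation}
The kernel of $\MM$ is $O(\ell^{-10})$ in $C^2$, so $\bvr-\MM\vr=O(\Gamma^3\ell^{10})$. Since $\MM\vr\ge1/\MM(1/\vr)\ge2/\Gamma$, the first assertion follows, and $\bvr\ge1/\Gamma$. Next,
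\[
\bvr(\bvu-\MM\vu)=\MM(\vJ-\vm)+\MM((\vr-R)\vu)+\big[\MM(R\vu)-\MM R\,\MM\vu\big].
\]
By \eqref{dual}, the first two terms are $O(\Gamma^4\ell^{10})$ in $C^1$. The bracket is an average of products of increments of two $C^{3/4}$ functions, cf.~\cite{CET}. It is $O(\Gamma^4\ell^3)$, and its gradient is $O(\Gamma^4\ell)$. As $|\nabla\bvr|\lesssim\Gamma^3\ell^{-1/2}$, we obtain
\[
|\bvu-\MM\vu|\lesssim\Gamma^5\ell^3,\qquad|\nabla(\bvu-\MM\vu)|\lesssim\Gamma^5\ell .
\]

Finally we apply $\MM$ to \eqref{RJ}. We have
\[
[\MM,\partial_{x_i}]f=\partial_{y_j}\big([\MM,B_{ji}]f\big)=[\MM,B_{ji}]\partial_{y_j}f,
\]
\[
\|[\MM,B]f\|_\infty\lesssim\ell^2\|f\|_\infty,\qquad\|[\MM,B]\nabla f\|_\infty\lesssim\ell^{3/2}\|f\|_{C^{3/4}},
\]
the last bound by integration by parts. A divergence in $y$ is also a divergence in $x$. Thus $\MM$ commutes with the derivatives in \eqref{RJ}, up to divergences of fields of size $O(\Gamma^3\ell^{3/2})$. Up to errors of the same size, $\MM\vu=\vu$, $\MM\vm=\bvr\vu$ and $\MM(\vm\otimes\vu)=\bvr\vu\otimes\vu$. We let $\bvr\vb$ be $\MM\vm$ plus the error in the first equation, and collect the remaining errors in $\mathbb F$. Since $\Gamma^6\ell^{3/2}=o(\ell)$, \eqref{err} follows.
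\end{proof}

\subsection{Global bounds}

\begin{Proposition}\label{PA}
There is an event $\Omega_N$ with $\prst[\Omega_N]\to1$ on which \eqref{err} holds and
\[
\|(\vu,R,1/R)\|_{L^\infty}+\|\MM G\|_{L^6}\lesssim1,\qquad\sup_t\|\bvu\|_{C^{1-\ep}}\prec1 .
\]
\end{Proposition}

\begin{proof}
We work on the events of Lemma \ref{Lsys} and of Lemma \ref{Lp}, the latter for the finitely many exponents used below. Membership in a space is understood with a bound independent of $N$.

\emph{Step 1: $p\in L^2$.} By \eqref{en}, $\|\MM\vm\|_{2\beta/(\beta+1)}\lesssim\|\bvr\|_\beta^{1/2}$. Hence (P1) gives
\[
\|\bvr(t)\|_\beta\lesssim1+\int_0^t(t-s)^{-\frac12-\frac d4(1-\frac1\beta)}\big(1+\|\bvr(s)\|_\beta^{1/2}\big)\D s .
\]
It follows that $\bvr\in L^\infty_tL^\beta$ for all $\beta<\infty$ if $d=2$, and for all $\beta<3$ if $d=3$. In the latter case $\vb\in L^2_tL^6$ yields $\bvr\vb\in L^2_tL^\beta$ for $\beta<2$. Then (P1) gives $\bvr\in L^2_tL^\beta$ for $\beta<6$, and by interpolation $\bvr\in L^\beta$ for $\beta<4$. In view of \eqref{i3}, $\bvr\in L^{2\gamma}$ in both cases. Lemma \ref{Lp} and \eqref{en} imply $p\in L^2$.

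\emph{Step 2: a supercritical moment of the velocity.} By \eqref{i3} there is $q\in(d,4]$, depending only on $n$ and $\gamma$, such that
\begin{equation}\label{q}
\lambda(q-2)^2<4\mu(q-1),\qquad(q-2)(2\gamma-1)\le q,
\end{equation}
uniformly on $\mathcal D_n$. As in Hoff \cite{Ho} and \cite{SWZ}, the first condition gives
\[
-\int L\bvu\cdot|\bvu|^{q-2}\bvu\ge\int|\bvu|^{q-2}\Big[\mu|\nabla\bvu|^2+\Big(\mu(q-2)-\frac\lambda4(q-2)^2\Big)\big|\nabla|\bvu|\big|^2\Big]\gtrsim\int|\bvu|^{q-2}|\nabla\bvu|^2 .
\]
For $H(\bvu)=|\bvu|^q/q$, system \eqref{sys} implies
\[
\DD(\bvr H)+\Div(\bvr H\vb)-\kappa\Delta(\bvr H)+\kappa\bvr\sum_iH''(\partial_i\bvu,\partial_i\bvu)=H'\cdot(L\bvu-\nabla\bar p+\Div\mathbb F).
\]
We integrate and absorb the pressure term by the dissipation that carries the weight $\bvr$:
\[
\frac{\D}{\D t}\int\bvr|\bvu|^q+c\int(1+\bvr)|\bvu|^{q-2}|\nabla\bvu|^2\lesssim\int\Big(1+\frac{\bar p^2}{\bvr}\Big)|\bvu|^{q-2}.
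\]
By \eqref{hold} with $\beta=2$, we have $\bar p^2/\bvr\lesssim\bvr^{\frac1{2\gamma-1}}(\MM(p^2))^{1-\frac1{2\gamma-1}}$. H\"older's inequality and the second condition in \eqref{q} bound the right-hand side by
\[
C\big(1+\|\bvu\|_2^2+\|p\|_2^2\big)\Big(1+\int\bvr|\bvu|^q\Big).
\]
Step 1, Gronwall's lemma and \eqref{poin} now yield
\begin{equation}\label{Lq}
\bvr|\bvu|^q\in L^\infty_tL^1,\qquad|\bvu|^{q/2}\in L^2_tW^{1,2}.
\end{equation}

\emph{Step 3: bounds on $\bvr$.} Since $q>d$, (P1) gives
\[
\|\bvr\|_{L^\infty}\lesssim1+\|\bvr\vb\|_{L^\infty_tL^q}\lesssim1+\|\bvr\|_{L^\infty}^{1-1/q}.
\]
So $\bvr$ is bounded. By \eqref{Lq} and interpolation, $\bvr\vb\in L^\beta$ for some $\beta>d+2$, and $\bvr$ is H\"older continuous by (P2).

Moreover, $\vb\in L^q_tL^{dq/(q-2)}$. For $m>0$, the function $y=\bvr^{-m}$ satisfies
\[
\frac{\D}{\D t}\|y\|_2^2+c\|\nabla y\|_2^2\le C\|\vb y\|_2^2\le\frac c2\|\nabla y\|_2^2+C\big(1+\|\vb\|^q_{dq/(q-2)}\big)\|y\|_2^2 .
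\]
Hence $1/\bvr\in L^\infty_tL^{2m}$ for every $m$. Together with H\"older continuity, this bounds $\bvr$ from below. By \eqref{RH}, $R$ is bounded above and below as well.

\emph{Step 4: higher integrability.} The momentum equation in \eqref{sys} can be written as
\[
\DD\bvm-\Div\big(\kappa\nabla\bvm+\bvr^{-1}\mathbb S(\nabla\bvm)\big)=\Div\mathbb H,\qquad|\mathbb H|\lesssim1+\bar p+|\bvu|^2+|\nabla\bvr|^2 .
\]
Suppose $\bvu\in L^{2\beta}$ with $\beta\in[2,6]$. Then (P2) gives $\nabla\bvr\in L^{2\beta}$ and $\|\nabla\bvu\|_{L^\beta}\lesssim1+\|\bar p\|_{L^\beta}$. On the other hand, $\|p\|_{L^\beta}\lesssim1+\|\nabla\bvu\|_{L^\beta}$ by Lemma \ref{Lp} and \eqref{err}. In view of \eqref{abs}, we conclude that $p,\nabla\bvu\in L^\beta$. By (P2), $\bvu\in L^{2\beta'}$ with
\[
\frac1{\beta'}=\max\Big\{\frac2\beta-\frac2{d+2},\ \frac16\Big\}.
\]
By \eqref{Lq} and Step 3 we may start from $2\beta=q(d+2)/d>d+2$. The iteration then reaches $\beta=6$ after finitely many steps. This gives $\MM G\in L^6$ and, as $6>d+2$, $\bvu\in L^\infty$. Hence $\vu\in L^\infty$.

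Finally we use (P2) with $\beta=(d+2)/\ep$. Since $\|p\|_{L^\beta}\prec1$ by \eqref{boot}, we obtain $\|\bvu\|_{C^{1-\ep}}\prec1$.
\end{proof}

\section{Regularity at intermediate scales}\label{I}

It remains to control the velocity at scales between $1/N$ and $\ell$. Fix a point $x_0$. Let $\phi(y)=\exp(-\sqrt{1+|y|^2})$ and
\[
\osc_r(t)=\frac1r\min_{\bm c}\Big(\int_{\mathbb R^d}\phi(y)\,|\vu(t,\Psi_t(x_0+ry))-\bm c|^2\D y\Big)^{1/2}.
\]
Let $1/N\le r\le\ell$ and $H\ge\Gamma^{1/4}$ be numbers, and let $t_0$ be a stopping time. With $\bm c$ the minimizer at time $t_0$, we introduce
\[
t=t_0+r^2s,\qquad x=\Psi_t(x_0+ry),\qquad\vU=\frac{\vu-\bm c}{rH},\qquad0\le s\le2s_0,\quad s_0=N^{-3\ep}.
\]
In this section $\nabla,\Delta,L$ stand for $r\nabla_x,r^2\Delta_x,r^2L_x$, expressed in $(s,y)$. Their coefficients differ from those of their principal parts at $(0,0)$ by $O(r^{2/3}(1+|y|))$. Formulas \eqref{qv} and \eqref{ito} remain valid with $Nr$ in place of $N$ and $\DD=\partial_s$, test functions on $\mathbb R^d$ being periodized. The equations become
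\begin{equation}\label{resc}
\DD^\Phi\vr=-r\Div(\vr\vu),\qquad\DD^\Phi(\vr\vU)=L\vU-H^{-1}\nabla p-r\Div(\vr\vU\otimes\vu).
\end{equation}
Put $e=\int\phi\vr|\vU|^2$. Since $|\vU|\lesssim\Gamma N$, \eqref{bad} implies
\begin{equation}\label{loc}
\int\phi(1+\vr^2)|\vU|^2\lesssim1+N^{2\ep}e,\qquad e\lesssim1+N^{2\ep}\int\phi|\vU|^2,\qquad\int\phi(\vr^2+p^2)\prec1 .
\end{equation}

\begin{Lemma}\label{Lcac}
On the event $\{t_0<\ts,\ \osc_r(t_0)\le H\}$ we have w.o.p.
\[
\sup_s\int\phi(1+\vr^2)|\vU|^2+\iint\phi|\nabla\vU|^2\prec1 .
\]
In particular, $\osc_r\prec H$ on $[t_0,t_0+2r^2s_0]$.
\end{Lemma}

\begin{proof}
We apply \eqref{ito} to $f=\vr|\vU|^2$ and $\psi=\phi$. As $|\nabla\phi|+|\Delta\phi|\lesssim\phi$ and $r|\vu|\le1$, relations \eqref{resc}, \eqref{loc} and \eqref{qv} give
\[
\D e+\mu\int\phi|\nabla\vU|^2\,\D s\le CN^{2\ep}(1+e)\D s+\D M,\qquad\D\la M\ra\lesssim e^2\D s,\qquad e(0)\prec1 .
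\]
Thus $\log(1+e)$ has drift at most $CN^{2\ep}$ and quadratic variation $O(s_0)$. By the exponential martingale inequality, it increases by at most $1$ w.o.p. Then $\la M\ra\prec1$, so $\sup|M|\prec1$ w.o.p., and the dissipation is bounded too.
\end{proof}

\begin{Lemma}\label{Lit}
Let $\vartheta=\Gamma^{-1/640}$, $\Gamma^{1/10}/N\le r\le\ell$ and $H\ge\Gamma^{1/4}$. On $\Omega_N\cap\{\sup_t\osc_r\le H\}$ we have $\sup_t\osc_{\vartheta r}\prec H$ w.o.p.
\end{Lemma}

\begin{proof}
Let $t_0$ be a multiple of $r^2s_0$. It suffices to prove the bound for $s\in[s_0,2s_0]$, and for all $s\le2s_0$ if $t_0=0$. Set $\zeta=\vartheta^4$, so that
\[
(Nr)^{-1/2}+H^{-1}+\Gamma^3r^{2/3}\lesssim\Gamma^{-1/20}=\zeta^8 .
\]
We write $f^\zeta=\MM_{r\zeta}f$, which is the Gaussian mollification at scale $\zeta$ in $y$. Let $\vr_*$ be the value of $R$ at $(s,y)=(0,0)$, truncated to the range given by Proposition \ref{PA}.

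\emph{Step 1: the density is weakly close to $\vr_*$.} With $\zeta'=(Nr)^{-1/2}$ we write
\[
\vr-\vr_*=(\vr-\vr^{\zeta'})+(\vr-R)^{\zeta'}+(R^{\zeta'}-\vr_*).
\]
The first term is the divergence of a field whose norm in $L^2(\phi)$ is $\prec\zeta'$. The second is $\prec\zeta'$ by Lemma \ref{Lav}. The third is $O(\Gamma^3r^{3/4}(1+|y|))$ by \eqref{RH}. Consequently,
\begin{equation}\label{hom}
|\la(\vr-\vr_*)\vU,\vpsi\ra|\prec\zeta^8\Big(\int\phi(|\vU|^2+|\nabla\vU|^2)\Big)^{1/2}\quad\mbox{if }|\vpsi|+|\nabla\vpsi|\le\phi^2 .
\end{equation}

\emph{Step 2: duality.} Let $\mathcal H=\kappa\Delta+\vr_*^{-1}L$, and let $\mathcal H_0$ be its principal part frozen at $(0,0)$. Fix $s_1\in[s_0/2,2s_0]$ and $|y_1|\le1$. Let $\vpsi(s)=e^{(s_1-s)\mathcal H_0}\vpsi(s_1)$, where $\la\bm f,\vpsi(s_1)\ra$ is an entry of $\nabla_y\bm f^\zeta(y_1)$. Gaussian bounds for systems with constant coefficients give
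\[
|\nabla^m\vpsi(s)|\lesssim(\zeta^2+s_1-s)^{-2-m/2}\phi^2,\qquad m\le3 .
\]
By \eqref{ito} and \eqref{resc},
\begin{align*}
\la\vr\vU,\vpsi\ra\Big|_0^{s_1}=M+\int_0^{s_1}\Big[&\la\vr\vU,(\mathcal H-\mathcal H_0)\vpsi\ra+\la(1-\vr/\vr_*)\vU,L\vpsi\ra\\
&+H^{-1}\la p,\Div\vpsi\ra+r\la\vr\vU\otimes\vu,\nabla\vpsi\ra\Big]\D s .
\end{align*}
The term at $s=0$ is $\prec1$, because $s_1\ge s_0/2$. If $t_0=0$, this holds for all $s_1\ge0$, since the derivative in $\vpsi$ can be moved onto the data. The time integral is $\prec\zeta^{-7}\zeta^8=\zeta$ by Lemma \ref{Lcac}, \eqref{loc} and \eqref{hom}.

We stop $M$ when $e$ exceeds the bound of Lemma \ref{Lcac}. By \eqref{qv}, its quadratic variation is then $\prec(Nr)^{-2}\zeta^{-10}\le\zeta^2$. By the Burkholder and Minkowski inequalities, the norm of $M$ in $L^2(\D s_1\D y_1)$ is $\prec\zeta$ w.o.p.

Using \eqref{hom} once more at time $s_1$, we obtain on the above range of $(s_1,y_1)$
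\begin{equation}\label{lip}
|\nabla\vU^\zeta|\prec1+\mathcal R,\qquad\|\mathcal R\|_{L^2}+\|\vU-\vU^\zeta\|_{L^2}\prec\zeta .
\end{equation}
The bound on $\vU-\vU^\zeta$ comes directly from Lemma \ref{Lcac}.

\emph{Step 3: the next scale.} Poincar\'e's inequality with the weight $\phi$ gives
\[
\frac{\osc_{\vartheta r}^2}{H^2}\lesssim\vartheta^{-d}\int\phi(y/\vartheta)\Big(|\nabla\vU^\zeta|^2+\vartheta^{-2}|\vU-\vU^\zeta|^2\Big)\D y .
\]
The region $|y|>1$ contributes $O(N^Ce^{-1/\vartheta})$. Divide the range of $s_1$ into intervals of length $\vartheta^2s_0$. By \eqref{lip}, the mean of the right-hand side over any such interval that ends before $\ts$ is $\prec1+\vartheta^{-7}\zeta^2\le2$. Hence the interval contains a first time at which $\osc_{\vartheta r}\le N^{C\ep}H$.

This is a stopping time. Lemma \ref{Lcac}, applied at the scale $\vartheta r$, gives $\osc_{\vartheta r}\prec H$ on the next interval. If $t_0=0$, the first interval is covered by Lemma \ref{Lcac} started at time zero. As there are polynomially many intervals, the proof is complete.
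\end{proof}

\subsection{Proof of Theorem \ref{T2}}

Proposition \ref{PA} gives $\osc_\ell\prec1$ on $\Omega_N$. Starting from $H=\Gamma^{1/4}$, we apply Lemma \ref{Lit} to the radii $r=\vartheta^i\ell$ until $Nr<\Gamma^{1/10}$. The number of steps is bounded by an absolute constant. If $\ep$ is small, we get $\osc_r\le\Gamma^{1/2}$ for all these radii, all $t<\ts$, and all $x_0$ in a grid of mesh $1/N$, with probability tending to one.

Let $1/\ell\le j\le N^{1+C_0\ep}$. One of our radii satisfies $1\le jr\prec\Gamma^{1/10}$. The kernel of $\Delta_j$ has zero mean, so, as in \eqref{bern},
\[
j\|\Delta_j\vu\|_\infty\lesssim(jr)^{5/2}\Gamma^{1/2}\prec\Gamma^{3/4}.
\]
For $j\le1/\ell$, Proposition \ref{PA} gives $j\|\Delta_j\vu\|_\infty\prec1$. In both ranges
\[
j\|\Delta_j(\vu-\vw)\|_\infty\lesssim j^{3\gamma/Q}\|p\|_{Q/\gamma}\prec1 .
\]
We sum over $j$ and use Proposition \ref{PS} for the remaining frequencies:
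\[
\|\vw\|_{C^1}\lesssim\Gamma^{4/5}+\Gamma N^{-\ep}=o(\Gamma).
\]
By \eqref{ode}, $\|p\|_{L^\infty}\le\max\{\|p(\vr_0)\|_\infty,\|G\|_{L^\infty}\}=o(\Gamma)$. Lemma \ref{Lmom} and Proposition \ref{PA} give $\|\vr^{\pm1}\|_Q=o(N^\ep)$. Finally, $\ts<T_{\max}$ by Proposition \ref{PS} and Lemma \ref{Lcont}.

Thus, with probability tending to one uniformly in $\vz\in\mathcal D_n$, the first two inequalities in \eqref{boot} still hold at time $\ts$. The probability that the third one fails on $[0,T]$ does not depend on $N$ and tends to zero as $\mathfrak K\to\infty$. Outside these events we have $\ts=T$ and $\|p\|_\infty+\|\vw\|_{C^{1,1/64}}\lesssim N$ on $[0,T]$. For fixed $N$, Lemma \ref{Lcont} bounds $\|(\vr,1/\vr,\vu)\|_{C^2}$ by an a.s.\ finite random variable that does not depend on $\vz\in\mathcal D_n$. Theorem \ref{T2} follows.

\section{Application of Baire's theorem}\label{B}

We return to the notation of Section \ref{P}, in which all noises are built from the same Brownian motions.

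\subsection{Stability with respect to the noise}

\begin{Lemma}\label{Lst}
For all $n$ and $K$ there is $\delta(n,K)\in(0,1/n)$ with the following property. Let $\tilde\theta$ be smooth, $\|\theta-\tilde\theta\|<\delta(n,K)$, and $\vz\in\mathcal D_n$. Let $\tilde S=(\tvr,\tvu,\tvu)$ be the classical solution for $\tilde\theta$, with its stopping time $\tau_K$, and let $S_j$ be a consistent approximation for $\theta$. Then
\[
\limsup_{j\to\infty}\prst\big[\mathsf d_{n\wedge\tau_K}(S_j,\tilde S)>1/n\big]\le1/n .
\]
\end{Lemma}

\begin{proof}
We consider $t\le n\wedge\tau_K$. Constants depend only on $n$ and $K$, and $o(1)$ denotes a process tending to zero uniformly in probability as $j\to\infty$. With probability tending to one, the energy of $S_j$ is bounded above and its mass is bounded below.

Let $\psi=\frac12|\tvu|^2-P'(\tvr)$. The relative energy is
\begin{align*}
\mathcal E_j&=\int\Big[\frac12\vr_j|\vu_j-\tvu|^2+P(\vr_j)-P'(\tvr)(\vr_j-\tvr)-P(\tvr)\Big]\\
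&=\int E(\vr_j,\vu_j)+\la\vr_j,\psi\ra-\la\vm_j,\tvu\ra+\int p(\tvr).
\end{align*}
Let $\Phi$ and $\tilde\vs_k$ belong to $\tilde\theta$. The function $\psi$ is continuous in time with values in $C^2$, and
\[
\D\psi=\big(\DD^\Phi\psi+\|\tilde\theta\|^2\Delta\psi\big)\D t-\sum_k\tilde\vs_k\cdot\nabla\psi\,\D W_k .
\]
By \eqref{cov}, the cross variation with the first equation in \eqref{weak} is $-2(\theta,\tilde\theta)\la\vr_j,\Delta\psi\ra\D t$. It\^o's product rule therefore gives
\begin{equation}\label{prod}
\begin{aligned}
\la\vr_j,\psi\ra(t)-\la\vr_0,\psi(0)\ra&=\int_0^t\Big[\la\vr_j,\DD^\Phi\psi\ra+\la\vm_j,\nabla\psi\ra+\|\theta-\tilde\theta\|^2\la\vr_j,\Delta\psi\ra\Big]\D s\\
&\quad+\sum_k\int_0^t\la\vr_j,(\vs_k-\tilde\vs_k)\cdot\nabla\psi\ra\D W_k+o(1).
\end{aligned}
\end{equation}
To justify this, replace $\psi$ by a Fej\'er mean. The product rule then involves finitely many scalar processes, and the residuals contribute $o(1)$. The Fej\'er means of $\psi$, $\tilde\vs_k\cdot\nabla\psi$ and $\DD^\Phi\psi$ converge in $C^2$, $C^1$ and $C$, respectively. By the energy bound, the error made in removing them is small in probability, uniformly for large $j$. The analogous formula holds for $\la\vm_j,\tvu\ra$.

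Apart from the terms containing $\theta-\tilde\theta$, these are the deterministic identities with $\partial_t$ replaced by $\DD^\Phi$. We add the energy inequality and use \eqref{path} for $\tilde S$, exactly as in \cite{FJN}:
\begin{align*}
&\mathcal E_j(t)+\int_0^t\!\!\int\mathbb S(\nabla(\vv_j-\tvu)):\nabla(\vv_j-\tvu)\le C\|\theta-\tilde\theta\|^2+M_j(t)+o(1)\\
&\qquad-\int_0^t\!\!\int\Big[\vr_j(\vu_j-\tvu)\otimes(\vu_j-\tvu):\nabla\tvu+\big(p(\vr_j)-p'(\tvr)(\vr_j-\tvr)-p(\tvr)\big)\Div\tvu\Big]\\
&\qquad+\int_0^t\!\!\int\Big[\frac{\vr_j-\tvr}{\tvr}\,L\tvu\cdot(\tvu-\vu_j)+L\tvu\cdot(\vv_j-\vu_j)\Big].
\end{align*}
Here $\la M_j\ra\le C\|\theta-\tilde\theta\|^2$ by \eqref{cov}. The second line is bounded by $C\int_0^t\mathcal E_j$. Distinguishing the sets $\{\vr_j\le2K\}$ and $\{\vr_j>2K\}$, we have for every $c>0$
\[
\int|\vr_j-\tvr||\vu_j-\tvu|\le C_c\,\mathcal E_j+c\|\vu_j-\tvu\|_2^2 .
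\]
By \eqref{poin}, $\|\vu_j-\tvu\|_2^2\lesssim\|\nabla(\vv_j-\tvu)\|_2^2+\mathcal E_j+\|\vu_j-\vv_j\|_2^2$. Gronwall's lemma yields
\[
\sup_t\mathcal E_j+\|\vv_j-\tvu\|^2_{L^2_tW^{1,2}}\le C\big(\|\theta-\tilde\theta\|^2+\sup_t|M_j|\big)+o(1).
\]
If the left-hand side is below a threshold depending on $n$ and $K$, then $\mathsf d_{n\wedge\tau_K}(S_j,\tilde S)\le1/n$. The lemma now follows from Doob's inequality.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}

Let $\mathcal P_n$ be the set of pairs $(\tilde\theta,K)$ such that $\tilde\theta$ is smooth and $\prst[\tau_K\le n]\le1/n$ for all $\vz\in\mathcal D_n$. Define
\[
\Theta_n=\bigcup_{(\tilde\theta,K)\in\mathcal P_n}\big\{\theta\ \big|\ \|\theta-\tilde\theta\|<\delta(n,K)\big\},\qquad\Theta_{\rm reg}=\bigcap_n\Theta_n .
\]
Each $\Theta_n$ is open. It is dense by Theorem \ref{T2} and \eqref{thN}, since $\theta^0$ and $\kappa$ are arbitrary. By Baire's theorem, $\Theta_{\rm reg}$ is a dense $G_\delta$ set. It does not depend on the probability basis.

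Fix $\theta\in\Theta_{\rm reg}$ and admissible data $\vz$. For large $n$ we have $\vz\in\mathcal D_n$, and there is $(\tilde\theta_n,K_n)\in\mathcal P_n$ with $\|\theta-\tilde\theta_n\|<\delta(n,K_n)$. Let $\tilde S_n$ be the corresponding classical solution, stopped at $\tau_{K_n}$. By Lemma \ref{Lst}, every consistent approximation for $\theta$ satisfies
\begin{equation}\label{cauchy}
\limsup_{j\to\infty}\prst\big[\mathsf d_n(S_j,\tilde S_n)>1/n\big]\le2/n .
\end{equation}

The sequence $\tilde S_n$ is itself a consistent approximation for $\theta$. Indeed, $\tau_{K_n}\to\infty$ in probability and $\tilde\theta_n\to\theta$, so the residuals tend to zero by \eqref{cov} and the energy equality. By \eqref{cauchy}, the sequence $(\tvr_n,\sqrt{\tvr_n}\tvu_n,\tvu_n)$ is Cauchy in probability in
\[
C([0,T];L^\gamma)\times C([0,T];L^2)\times L^2(0,T;W^{1,2})\qquad\mbox{for every }T .
\]
This convergence allows us to pass to the limit in every term of \eqref{weak}. The limit $S$ is a finite energy weak solution. It is adapted to the filtration of $(W_k)$ and satisfies the energy equality for a.a.\ $t$. This proves the first assertion.

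Letting $n\to\infty$ in \eqref{cauchy} gives the third assertion. The second follows from the third, because a finite energy weak solution is a constant consistent approximation. Theorem \ref{T1} is proved.

\subsection{Proof of Corollary \ref{C1}}

Let $\omega'$ be a point of continuity of $\vz$, and let $\omega^M$ be the node of the cell that contains $\omega'$. Then $\vz(\omega^M)\to\vz(\omega')$, so $S_{h(M)}(\vz(\omega^M))$ is a consistent approximation for $\vz(\omega')$. By Theorem \ref{T1}, it converges to $S(\vz(\omega'))$ in $\prst$-probability. This holds for $\prst'$-a.a.\ $\omega'$. Dominated convergence gives a jointly measurable version of the limit and convergence in $\prst'\otimes\prst$-probability.

\section{Concluding remarks}\label{R}

For a generic transport noise, the data determine the flow for all times, and no hypothesis on the size of the approximate solutions is needed. In three dimensions the theorem also provides weak solutions for all $\gamma\in(1,3/2]$, below the classical existence range.

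The perturbation can be small in its effect as well as in its size. Lemma \ref{Lst} with $\tilde\theta=0$ shows that, as $\theta\to0$ in $\Theta_{\rm reg}$, the solutions converge to the deterministic classical solution on every compact part of its life span. We do not know whether they converge after a blow-up. Uniqueness for $\theta=0$ remains open.

The set $\Theta_{\rm reg}$ is not explicit. A generic element of $\Theta$ has a continuous covariance but no Sobolev regularity in space, and we obtain no information on a prescribed spectrum such as a power law. For smooth noise we prove only Theorem \ref{T2}. Corollary \ref{C1} applies to any consistent method, but we have not verified consistency for a particular discretization of the noise.

Finally, the restrictions in \eqref{i3} enter only in Steps 1 and 2 of the proof of Proposition \ref{PA}. Any wider range of parameters in which \eqref{Lq} holds for the averaged system, with some $q>d$, would extend all our results to that range.

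\end{document}
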